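\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[Resurgence of the Weyl series]{The resurgence properties of\\ the Weyl series of a convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1994, Berry and Howls conjectured that the Weyl series of a plane billiard diverges factorially at a rate set by a periodic orbit, and that an error function switches this orbit on across a Stokes line. We prove that the series diverges factorially for every analytic convex domain of positive curvature. The first singularity of its Borel transform on the positive axis lies at exactly twice the width of the domain, even when there are shorter periodic orbits. In an analytic neighbourhood of the disc we prove the conjectures in full, with explicit constants. We also find analytic convex domains whose rate of divergence is not set by any real or complex periodic orbit. As applications, the heat invariants alone determine the width, and they determine a non-degenerate domain with two axes of symmetry up to two possibilities.
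\end{abstract}
\maketitle

\section{Introduction and main results}\label{section1}

The expansion of the heat trace is among the oldest tools of spectral geometry. If $\Omega$ is a plane domain bounded by a smooth Jordan curve and $\lambda_j$ are its Dirichlet eigenvalues, then
\[
\sum_j e^{-\lambda_j\tau}\sim\frac{|\Omega|}{4\pi\tau}+\sum_{n=1}^\infty a_n\tau^{\frac n2-1}\qquad(\tau\to0^+),
\]
where the heat invariants $a_n$ are boundary integrals of polynomials in the curvature and its derivatives. Equivalently, the regularised trace of the resolvent has the large $k$ expansion
\begin{equation}\label{weyl}
g(k)=\int_0^{+\infty}e^{-k^2\tau}\Big(\sum_j e^{-\lambda_j\tau}-\frac{|\Omega|}{4\pi\tau}\Big)d\tau\sim\sum_{n=1}^\infty\frac{c_n}{k^n},\qquad c_n=\Gamma\Big(\frac n2\Big)a_n,
\end{equation}
which is called the Weyl series. For the disc, Stewartson and Waechter \cite{SW} computed its first terms by integrating Debye's expansions of the Bessel functions over the order.

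The late terms of Debye's expansions were found formally by Dingle \cite{Dingle}. When the argument is at least the order, they were established by Nemes \cite{Nemes}, together with the smoothing of the Stokes discontinuities, by means of the adjacent saddles of Berry and Howls \cite{BH91}. For later work on general equations of the second order, see \cite{Nemes2,Nikolaev}. These theories concern one variable, and they do not give the late terms of \eqref{weyl} even for the disc, because of cancellation in the integral over the order.

In 1994, Berry and Howls \cite{BH94} made the following conjectures about the Weyl series.
\begin{enumerate}
\item[(a)] The $c_n$ diverge factorially, at a rate controlled by the shortest \emph{accessible} real or complex periodic billiard orbit.
\item[(b)] If this orbit has two bounces, it is the first saddle of the chord length that is met on climbing from the chords of length zero.
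\item[(c)] After optimal truncation, the contribution of this orbit to the remainder is switched on by an error function across the line $k>0$, in accordance with \cite{Berry}.
\end{enumerate}
They tested the conjectures on the disc and on a family of other domains. The dominant orbit was not always the shortest one, and it was sometimes complex. Howls and Trasler \cite{HT1,HT2} studied corners and balls. Van den Berg, Gilkey and Kirsten \cite{BGK} showed that heat invariants can grow arbitrarily fast in the smooth category, and gave factorial upper bounds for closed analytic manifolds. The singularities of the wave trace at the origin \cite{Ivrii} and at a non-degenerate periodic orbit \cite{GM} are known modulo smooth functions, but these results do not relate the two. We know of no proof of (a)--(c) for any smooth plane domain, the disc included.

This paper proves the divergence, and identifies the first accessible real orbit, for all analytic convex domains of positive curvature. It also proves (a)--(c) near the disc and shows that (a) fails in general. The main new device is a flow on inscribed polygons which lengthens every chord at the same time.

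Our first theorem does not require convexity. We define the Borel transform of the Weyl series by
\[
B(t)=\sum_{n=2}^\infty \frac{c_n}{(n-2)!}t^{n-2}.
\]

\begin{theorem}\label{thm1}
If $\partial\Omega$ is real analytic, then $B$ has a positive radius of convergence. For small $t>0$ we have, in the sense of distributions,
\begin{equation}\label{wave}
\sum_j\cos\big(t\sqrt{\lambda_j}\big)=-\frac{|\Omega|}{2\pi t^2}+B(t).
\end{equation}
\end{theorem}

By an \emph{oval} we mean a convex domain with a real analytic boundary of positive curvature. Let $\rho(\theta)$ be the radius of curvature at the point with outer normal $\nn(\theta)=(\cos\theta,\sin\theta)$. Let $W(\theta)$ be the width in this direction and let $w=\min W$ be \emph{the} width. Each minimum of $W$ gives a two-bounce orbit of length $2w$. Put
\[
R(\phi)=\sqrt{W(\phi)^2+W'(\phi)^2},\qquad
\mathfrak a(\phi)=\frac1{2\pi}\sqrt{\rho(\phi)\rho(\phi+\pi)\big(\rho(\phi)+\rho(\phi+\pi)\big)} .
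\]
Thus $R(\phi)$ is the distance between the points with normals $\pm\nn(\phi)$. The functions $R-w$ and $W-w$ have the same zeros, with the same orders. By Laplace's method there are constants $C_\Omega>0$ and $\beta$ such that
\begin{equation}\label{const}
\frac1{2\sqrt{\pi k}}\int_0^{2\pi}\mathfrak a(\phi)e^{-2kR(\phi)}d\phi\sim C_\Omega k^{-\beta}e^{-2wk}\qquad(k\to+\infty).
\end{equation}
Here $\beta-\frac12$ is the reciprocal of the highest order of a zero of $W-w$, and $\beta=\frac12$ if $W$ is constant. If the width is realised by a single non-degenerate chord, with radii of curvature $\rho_1,\rho_2$ at its ends, then
\begin{equation}\label{generic}
\beta=1,\qquad C_\Omega=\frac1{2\pi}\sqrt{\frac{w\rho_1\rho_2}{\rho_1+\rho_2-w}} .
\end{equation}
The second theorem is our main resurgence result. It has no non-degeneracy hypothesis.

\begin{theorem}\label{thm2}
For every oval, $B$ continues analytically to a neighbourhood of $[0,2w]$ cut along $[2w,+\infty)$, and
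\begin{equation}\label{blowup}
B(t)\sim C_\Omega\frac{\Gamma(2-\beta)}{(2w-t)^{2-\beta}}\qquad(t\to2w^-).
\end{equation}
In particular,
\[
\frac1{2w}\le\limsup_{n\to\infty}\Big(\frac{|c_n|}{n!}\Big)^{1/n}<+\infty .
\]
The identity \eqref{wave} holds for $0<t<4r_\Omega$, where $r_\Omega$ is the inradius.
\end{theorem}

Consequently the heat invariants of an oval determine its width, and so does its spectrum. The orbit of length $2w$ is the one described in (b). It need not be the shortest. An oval close to an equilateral triangle has a three-bounce orbit of length about $\sqrt3\,w$, and $B$ is regular at that length. For centrally symmetric ovals, $4r_\Omega=2w$.

The late coefficients are governed by the nearest singularity in the whole complex plane. The next theorem proves (a)--(c) for an open set of domains which contains the disc and the ellipses of small eccentricity.

\begin{theorem}\label{thm3}
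There is an $\varepsilon_0>0$ with the following property. Suppose that $\rho(\theta)$ is holomorphic and satisfies $|\rho(\theta)-1|\le\varepsilon_0$ in the strip $|\Im\theta|<2$. Then
\begin{equation}\label{late}
c_n\sim C_\Omega\frac{\Gamma(n-\beta)}{(2w)^{n-\beta}}\qquad(n\to+\infty).
\end{equation}
Moreover, if $|k|\to\infty$, $\vartheta=\arg k=\cO(|k|^{-1/2})$ and $N=2w|k|+\cO(1)$, then
\begin{equation}\label{smooth}
g(k)-\sum_{n=1}^{N-1}\frac{c_n}{k^n}=\pi iC_\Omega k^{-\beta}e^{-2wk}\Big(\erf\big(\vartheta\sqrt{w|k|}\big)+o(1)\Big).
\end{equation}
\end{theorem}

For the unit disc, \eqref{late} reads $c_n\sim\sqrt{2/\pi}\,\Gamma(n-\frac12)4^{-n}$.

Some condition on the width of the strip is necessary. Let $\gamma(s)$ be the arc length parametrisation of $\partial\Omega$, continued analytically. A \emph{complex periodic orbit} is a cyclic sequence of points $\gamma(s_i)$, with non-zero square roots $r_i$ of $(\gamma(s_{i+1})-\gamma(s_i))\cdot(\gamma(s_{i+1})-\gamma(s_i))$, at which the length $\sum r_i$ is stationary.

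\begin{theorem}\label{thm4}
For all sufficiently small $\delta,\eta>0$ there is an oval of perimeter $2\pi$ with the following properties. Its curvature $\kappa(s)$ satisfies $|\kappa-1|<\eta$ in the strip $|\Im s|<\delta$ and cannot be continued beyond this strip. The radius of convergence of $B$ is at most $2000\delta$. The length of every complex periodic orbit is either zero or of modulus at least $2$.
\end{theorem}

Finally, we consider the inverse problem. Let $\mathscr S$ be the class of ovals that are symmetric in both coordinate axes, whose width is realised only by the vertical axis, and whose curvature $\kappa_0$ at the ends of this axis satisfies $w\kappa_0\ne1,2$.

\begin{theorem}\label{thm5}
If two ovals in $\mathscr S$ have the same $a_n$ for all large $n$ and the same sign of $1-w\kappa_0$, then they coincide.
\end{theorem}

Zelditch \cite{Z1,Z2} proved such uniqueness theorems with the whole spectrum as data, and under weaker symmetry assumptions. The point of Theorem \ref{thm5} is that the local invariants suffice.

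The paper is arranged as follows. In Section \ref{section2} we write $g$ as a sum over polygons and prove Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{section3}. Section \ref{section4} treats the late coefficients and contains the proofs of \eqref{late} and Theorem \ref{thm4}. The Berry transition \eqref{smooth} is derived in Section \ref{section5}, and Theorem \ref{thm5} in Section \ref{section6}. We close with a discussion in Section \ref{section7}. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

\section{Representation by inscribed polygons}\label{section2}

\subsection{The boundary formula}
We combine the multiple reflection expansion of Balian and Bloch \cite{BB} with Rellich's identity. For $x,y\in\partial\Omega$, put
\[
r=|x-y|,\qquad G=\frac{K_0(kr)}{2\pi},\qquad \nu(x,y)=\frac{(y-x)\cdot\nn(y)}{r^2},\qquad h(x)=x\cdot\nn(x).
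\]
The function $\nu$ is analytic and equals $\kappa/2$ on the diagonal. Let $\mathsf S$, $\mathsf S_1$ and $\mathsf N$ be the operators on $\partial\Omega$ with kernels
\[
G,\qquad \nn(x)\cdot\nn(y)\,G,\qquad 2\,\partial_{\nn(y)}G=-\frac1\pi\nu(x,y)\,krK_1(kr),
\]
and let $\mathsf T=-\partial_s\mathsf S\partial_s+k^2\mathsf S_1$. By the jump relations and Maue's formula (see \cite{Kress}), the potential $-2\int\partial_{\nn(y)}G\,f\,ds$ has interior boundary value $(I-\mathsf N)f$ and normal derivative $2\mathsf Tf$. Since $\|\mathsf N\|=\cO(1/|k|)$ for $|\arg k|\le\frac\pi4$, the Dirichlet-to-Neumann operator of $k^2-\Delta$ is $\Lambda=2\mathsf T(I-\mathsf N)^{-1}$ for large $k$ in this sector.

The operators $\mathsf T$ and $\mathsf N$ are pseudodifferential of orders $1$ and $-3$. Hence $Z(k)=\Tr\big(h(\Lambda-2\mathsf T)\big)$ exists, and the Neumann series gives
\begin{equation}\label{polygons}
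Z(k)=\sum_{p=2}^\infty2\int G(s_1,s_p)\big(\partial_{s_1}\partial_{s_p}+k^2\,\nn(s_1)\cdot\nn(s_p)\big)\Big[h(s_p)\prod_{i=1}^{p-1}\mathsf N(s_i,s_{i+1})\Big]ds_1\cdots ds_p .
\end{equation}

To identify $Z$, let primes denote derivatives in $z=k^2$, and let $\psi_j$ be the normal derivatives of the normalised eigenfunctions. Green's formula gives $\Lambda''=-2\sum_j\psi_j\otimes\psi_j/(\lambda_j+z)^3$. Rellich's identity \cite{Rellich} states that $\int h\psi_j^2\,ds=2\lambda_j$. The kernel of $\mathsf T''$ is $-\partial_{\nn(x)}\partial_{\nn(y)}G''$, which equals $-1/(8\pi z)$ on the diagonal. As $\int h\,ds=2|\Omega|$, we find
\[
Z''=-4\sum_j\frac{\lambda_j}{(\lambda_j+z)^3}+\frac{|\Omega|}{2\pi z}=(2zg)''.
\]
We shall see in Subsection \ref{sub23} that $Z=\cO(k)$. Since $zg=\cO(k)$ as well,
\begin{equation}\label{Zg}
Z(k)=2k^2g(k)+\text{const}.
\end{equation}

\subsection{Polygons in an arc}
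Let $\gamma(\theta)$ be a regular analytic parametrisation of $\partial\Omega$ with period $2\pi$. For $|\theta-\theta'|<2\pi$ we have $|\gamma(\theta)-\gamma(\theta')|=|\theta-\theta'|\,q(\theta,\theta')$, with $q$ positive and analytic. We regard the $p$th term of \eqref{polygons} as an integral $\int I_p\,d\theta_1\cdots d\theta_p$ over closed polygons. The edges have lengths $r_i=|\gamma(\theta_{i+1})-\gamma(\theta_i)|$, where $\theta_{p+1}=\theta_1$, and the total length is $L=\sum r_i$.

Recall that $(zK_1(z))'=-zK_0(z)$ and $K_0'=-K_1$. Once the order of the $\theta_i$ is fixed, $I_p$ is therefore a sum of boundedly many terms
\begin{equation}\label{terms}
k^{2-j}Q(\theta_1,\ldots,\theta_p)\prod_{i=1}^p\Psi_i(kr_i),\qquad j=0,1,2.
\end{equation}
Here $Q$ is a product of $\cO(p)$ factors, taken from a finite list of analytic functions of two of the variables. Moreover $\Psi_p=K_0$, and every other $\Psi_i(z)$ is $zK_0(z)$ or $zK_1(z)$, except that $\Psi_1$ may be $K_0$ when $p=2$.

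Consider the polygons whose least and greatest vertices are $a=m-\alpha$ and $b=m+\alpha$, and write $\theta_i=m+\alpha u_i$. Then $u$ ranges over the set $U_p$ of points of $[-1,1]^p$ with $\min u_i=-1$ and $\max u_i=1$. The density of these polygons with respect to $da\,db=2\,dm\,d\alpha$ is
\begin{equation}\label{H}
H(m,\alpha;k)=\sum_{p=2}^\infty\alpha^{p-2}\int_{U_p}I_p\,du=\sum_{j=0}^2k^{2-j}F_j(m,\alpha,k\alpha).
\end{equation}
The second form results from \eqref{terms} and
\begin{equation}\label{kr}
kr_i=k\alpha\,\ell_i\,q(m+\alpha u_i,m+\alpha u_{i+1}),\qquad\ell_i=|u_i-u_{i+1}|,\qquad\sum\ell_i\ge4 .
\end{equation}
These formulas also define $H$ and $F_j$ for complex arguments. Convergence is controlled by the following lemma, which is proved in Appendix \ref{appendixb}.

\begin{lemma}\label{lem1}
Fix $0<c<C$ and $0<\eta<1$. Let $x>0$. Suppose that on a set $U\subset U_p$ the functions $z_i$ satisfy $cx\ell_i\le\Re z_i\le|z_i|\le Cx\ell_i$ and $\sum\Re z_i\ge E$. Then, with $C_1=C_1(c,C,\eta)$,
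\[
\int_U\prod_{i=1}^p|\Psi_i(z_i)|\,du\le C_1(1+\log^2x)\Big(\frac{C_1}{1+x}\Big)^{p-2}e^{-(1-\eta)E}.
\]
Also, for $T>0$, any set of polygons with $L\ge T$ contributes $\cO(e^{-(1-\eta)T\Re k})$ to \eqref{polygons} as $k\to\infty$ in $|\arg k|\le\frac\pi4$.
\end{lemma}

We apply the lemma with $z_i=kr_i$ and $x=|k\alpha|$. Under its hypotheses, \eqref{H} converges geometrically if $|\alpha|$ is small or if $|k|$ is large.

We call $f(k)$ an \emph{analytic symbol} if there are a $\delta>0$ and a function $A$, holomorphic for $|\sigma|\le\delta$, such that
\[
f(k)=k\int_0^\delta e^{-k\sigma}A(\sigma)\,d\sigma+\cO(e^{-\delta\Re k})\qquad(k\to\infty,\ |\arg k|\le\delta).
\]
Then $f(k)/k$ is an analytic symbol too. The next lemma is also proved in Appendix \ref{appendixb}.

\begin{lemma}\label{lem2}
Let $F(\varepsilon,x)$ be holomorphic for $|\varepsilon|\le2\varepsilon_1$ and for $x$ in a sector about the positive axis. Suppose that $|F|\le C(1+\log^2|x|)e^{-c|x|}$. Then $k\int_0^{\varepsilon_1}F(\varepsilon,k\varepsilon)\,d\varepsilon$ is an analytic symbol. If $F=\sum_lF^{(l)}(x)\varepsilon^l$, the coefficient of $k^{-l}$ in its expansion is $\int_0^{+\infty}x^lF^{(l)}(x)\,dx$. Uniform and holomorphic dependence on parameters is preserved.
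\end{lemma}

\subsection{Proof of Theorem \ref{thm1}}\label{sub23}
For small complex $\alpha$ and small $|\arg x|$, Lemma \ref{lem1} and \eqref{kr} give $|F_j(m,\alpha,x)|\le C(1+\log^2|x|)e^{-c|x|}$. A polygon that does not lie in a short arc has $L\ge c$, so such polygons contribute an exponentially small amount. By Lemma \ref{lem2}, $Z(k)/k$ is an analytic symbol. This proves \eqref{Zg}. It also shows that $b(t)=\sum_{n\ge1}c_nt^n/n!$ converges near the origin and that
\begin{equation}\label{local}
\frac{g(k)}k=\int_0^\delta e^{-kt}b(t)\,dt+\cO(e^{-\delta k}),\qquad b''=B.
\end{equation}

To obtain \eqref{wave}, and for later use, we attach to a function $f$ of polynomial growth its \emph{major} in the sense of \'Ecalle,
\[
\mathcal Mf(t)=\int_{k_0}^{+\infty}e^{kt}f(k)\,dk\qquad(\Re t<0).
\]
A change of $k_0>0$ adds an entire function. If $f=\cO(e^{-Tk})$, then $\mathcal Mf$ is holomorphic for $\Re t<T$. If $f$ is the Laplace transform of a tempered distribution $u$ on $[0,+\infty)$, then $\mathcal Mf(t)=\langle u(t'),e^{k_0(t-t')}/(t'-t)\rangle$. In that case the boundary values of $\mathcal Mf$ from above and from below differ by $2\pi iu$.

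Now $-dg/dk=\sum_j2k/(\lambda_j+k^2)^2-|\Omega|/(2\pi k)$. Hence $g/k$ is the Laplace transform of a tempered distribution whose second derivative on $t>0$ is $\sum_j\cos(t\sqrt{\lambda_j})+|\Omega|/(2\pi t^2)$. Comparing the jumps of the majors in \eqref{local} gives \eqref{wave}.

\section{Proof of the resurgence formula}\label{section3}

In this section $\Omega$ is an oval, $\theta$ is the angle of the normal and $\kappa=1/\rho$. The function $\nu$ then has a positive lower bound.

\subsection{A flow that lengthens all chords}
A polygon that can be translated into the interior of $\Omega$ is not a billiard orbit; this observation is the basis of \cite{Bezdek}. We need a version that applies to each edge separately.

Move the points of the arc $[m-\alpha,m+\alpha]$ with angular velocity $\dot\theta=\kappa(\theta)\sin(\theta-m)$. The velocity of $\gamma(\theta)$ is then $\cos(\theta-m)\nn(\theta)-\nn(m)$. The last vector is the same for all points and does not affect distances. Hence the chord $r$ from $x=\gamma(\theta)$ to $y=\gamma(\theta')$ satisfies
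\begin{equation}\label{expand}
\dot r/r=\nu(x,y)\cos(\theta'-m)+\nu(y,x)\cos(\theta-m).
\end{equation}
This is positive as long as $\alpha<\frac\pi2$.

We let $m$ and $\alpha$ follow the ends of the arc. With $\kappa_\pm=\kappa(m\pm\alpha)$, we have $\dot\alpha=\frac12(\kappa_++\kappa_-)\sin\alpha$. Taking $\alpha$ as the time and writing $\theta=m+\alpha v$, we obtain
\begin{equation}\label{ode}
\frac{dm}{d\alpha}=\frac{\kappa_+-\kappa_-}{\kappa_++\kappa_-},\qquad
\alpha\frac{dv}{d\alpha}=\frac{2\kappa(m+\alpha v)\sin(\alpha v)}{(\kappa_++\kappa_-)\sin\alpha}-\frac{dm}{d\alpha}-v .
\end{equation}
The last right-hand side vanishes when $\alpha=0$ and when $v=\pm1$, so the system is regular at $\alpha=0$.

Let $m(\phi,\alpha)$ be the solution with $m(\phi,\frac\pi2)=\phi+\frac\pi2$. It is even in $\alpha$, and it is a diffeomorphism of the circle in $\phi$. The solution $v$ with initial value $u$ at $\alpha=0$ is an increasing analytic diffeomorphism of $[-1,1]$ in $u$. If we label the vertices by these initial values, then $r_i=\alpha\ell_i\tilde q(\phi,\alpha,u_i,u_{i+1})$, where $\tilde q$ is positive and analytic for $0\le\alpha\le\frac\pi2$. By \eqref{expand}, for each $\alpha_1<\frac\pi2$,
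\begin{equation}\label{rate}
c\le\alpha\,\partial_\alpha\log r_i\le C\qquad(0\le\alpha\le\alpha_1),
\end{equation}
uniformly over all edges of all polygons.

Let $d=2\alpha q(m-\alpha,m+\alpha)$ be the chord joining the ends of the arc, so that $L\ge2d$. Along the flow, $\partial_\alpha\log d$ is a positive multiple of $\cos\alpha$. Hence $d$ increases to a non-degenerate maximum $R(\phi)$ at $\alpha=\frac\pi2$. Near this point we use the holomorphic coordinate $y$ defined by
\begin{equation}\label{y}
2d=2R(\phi)-y^2,\qquad y>0\ \text{ for }\ \alpha<\tfrac\pi2 .
\end{equation}
If $R(\phi)=w$, the chord is normal to the boundary at both ends, and both values of $\nu$ in \eqref{expand} equal $1/w$. In this case $|d\alpha/dy|=\frac12\sqrt{\kappa_++\kappa_-}$ at $y=0$.

Now put
\[
H_\phi(\alpha;k)=\partial_\phi m(\phi,\alpha)\,H(m(\phi,\alpha),\alpha;k),\qquad g_\phi(k)=\frac1{k^2}\int_0^{\pi/2}H_\phi(\alpha;k)\,d\alpha .
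\]
By \eqref{Zg},
\begin{equation}\label{split}
g(k)=\int_0^{2\pi}g_\phi(k)\,d\phi+\frac{\text{const}}{k^2}+\frac{Z^*(k)}{2k^2},
\end{equation}
where $Z^*$ is the contribution of the polygons whose normals $\nn(\theta_i)$ do not lie in an open half of the circle.

A closed curve of length $L$ lies in a disc of radius $L/4$. So if $L<4r_\Omega$, a translation by some vector $-e$ takes the polygon into the interior of $\Omega$, and then $e\cdot\nn(\theta_i)>0$ for all $i$. Lemma \ref{lem1} therefore gives
\begin{equation}\label{Zstar}
Z^*(k)=\cO(e^{-Tk})\qquad\text{for every }T<4r_\Omega .
\end{equation}
As in Subsection \ref{sub23}, $g_\phi$ satisfies \eqref{local} with a function $b_\phi$ in place of $b$, uniformly in $\phi$. It follows that
\begin{equation}\label{Bphi}
B(t)=\int_0^{2\pi}b_\phi''(t)\,d\phi+\text{const}.
\end{equation}

\subsection{Polygons near a doubled chord}
Let $H^-$ denote the series \eqref{H} with an extra factor $(-1)^p$ in its $p$th term.

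\begin{lemma}\label{lem3}
There are a $\delta>0$ and a holomorphic function $\mathcal A$ such that, when $|\Im m|$, $|\alpha-\frac\pi2|$ and $|\arg k|$ are at most $\delta$,
\begin{equation}\label{cluster}
H(m,\alpha;k)=k^3e^{-2kd}\Big(\int_0^\delta e^{-k\sigma}\mathcal A(m,\alpha,\sigma)\,d\sigma+\cO(e^{-\delta\Re k})\Big).
\end{equation}
The same holds for $H^-$ with a function $\mathcal A^-$. If $m$ is real, $\alpha=\frac\pi2$ and the chord is normal to the boundary at both ends $a,b$, then
\begin{equation}\label{amp}
\mathcal A(m,\tfrac\pi2,0)=\rho(a)\rho(b)/\pi,\qquad\mathcal A^-(m,\tfrac\pi2,0)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\varepsilon_1>0$. Suppose that some $u_i$ is farther than $\varepsilon_1$ from $\pm1$, or that more than two edges pass between the two ends. For real $m,\alpha$, strict convexity then gives $L\ge2d+c$. Small complex changes of $m$ and $\alpha$ multiply each $r_i$ by a factor close to $1$. By Lemma \ref{lem1}, these polygons contribute only to the error term if $\delta$ is small.

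Every other polygon consists of two paths of short edges, one through $a$ and one through $b$, joined by two long edges. There are $\cO(p^4)$ combinatorial types. The $p-2$ free vertices have the form $a+\alpha\xi_i$ or $b-\alpha\xi_i$ with $0\le\xi_i\le\varepsilon_1$. On the long edges we insert
\[
K_0(kr)=\int_0^{+\infty}\frac{e^{-k(r+\sigma)}\,d\sigma}{\sqrt{\sigma(2r+\sigma)}},\qquad
krK_1(kr)=k\int_0^{+\infty}\frac{(r+\sigma)e^{-k(r+\sigma)}\,d\sigma}{\sqrt{\sigma(2r+\sigma)}},
\]
with variables $\sigma_1$ and $\sigma_2$. The range where one of these exceeds $\varepsilon_1$ again contributes only to the error term.

Let $\varepsilon$ be the largest of the $\xi_i,\sigma_1,\sigma_2$, and write $\xi_i=\varepsilon\hat\xi_i$, $\sigma_j=\varepsilon\hat\sigma_j$ and $x=k\varepsilon$. The measure $(\sigma_1\sigma_2)^{-1/2}d\xi\,d\sigma$ becomes $\varepsilon^{p-2}d\varepsilon$ times a measure of mass $\cO(p)$. The total exponent is
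\[
k(L+\sigma_1+\sigma_2)=2kd+x\Phi,
\]
where $\Phi$ is holomorphic in $\varepsilon$ near $0$.

Let $V_a$ and $V_b$ be the total variations of $\hat\xi$ along the two paths. The path through $a$ contains the value $\hat\xi=0$, so the sum of its two end values is at most $V_a$; likewise at $b$. Let $\omega_a,\omega_b\in(0,\pi)$ be the angles between the chord and the boundary. For real $m,\alpha$ and $\varepsilon=0$, it follows that
\[
\Phi\ge\alpha\rho(a)(1-|\cos\omega_a|)V_a+\alpha\rho(b)(1-|\cos\omega_b|)V_b+\hat\sigma_1+\hat\sigma_2 .
\]
Small complex changes of $m,\alpha,\varepsilon$ alter $\Phi$ by a small multiple of $V_a+V_b$. Hence
\[
\Re(x\Phi)\ge c|x|(V_a+V_b+\hat\sigma_1+\hat\sigma_2)\ge c|x|
\]
in a sector of the $x$-plane. On the short edges we use $|e^z\Psi_i(z)|\le C_\eta e^{\eta|z|}$ with small $\eta$; for $K_0$ there is an additional integrable logarithm.

Each term \eqref{terms} thus contributes $k^2e^{-2kd}$, times $k^{-j}$ with $0\le j\le3$, times an integral of the type in Lemma \ref{lem2}. Its integrand is bounded by $C^p(1+\log^2|x|)e^{-c|x|}$ times the modulus of the factor
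\begin{equation}\label{count}
\varepsilon^{p-2}\ \text{ if the edge $r_p$ is long},\qquad x\varepsilon^{p-3}\ \text{ if it is short}.
\end{equation}
The sum over $p$ converges for small $\varepsilon$, and Lemma \ref{lem2} gives \eqref{cluster}.

By \eqref{count}, the leading term comes from $p=2$ and from $p=3$ with $r_3$ short. At a doubly normal chord the first derivatives of the long edges vanish, so only the term $k^2\nn\cdot\nn$ in \eqref{polygons} matters. On a long edge,
\[
2G\sim\frac{e^{-kd}}{\sqrt{2\pi kd}},\qquad\mathsf N\sim-\sqrt{\frac k{2\pi d}}\,e^{-kd}.
\]
Also $\nn(a)\cdot\nn(b)=-1$ and $h(a)+h(b)=d$, and the integral of $2G$ over a short edge is asymptotic to $1/k$. Each of the two cases therefore contributes $k^2e^{-2kd}/(2\pi)$ to the density with respect to arc length at $a$ and $b$. They add in $H$ and cancel in $H^-$, which proves \eqref{amp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
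Put $f=g_\phi/k$. All estimates below are uniform in $\phi$. Fix $\alpha_1<\frac\pi2$, and then a small $\eta>0$. For large real $k$, deform the path of integration in $g_\phi$ into three pieces: the segment from $0$ to $\alpha_1e^{i\eta}$, the circular arc from there to $\alpha_1$, and the interval $[\alpha_1,\frac\pi2]$. Write $f=f_1+f_2+f_3$ accordingly.

We may compute $H_\phi$ with either labelling of the vertices, since the results are holomorphic in $\alpha$ and agree for real $\alpha$. On the first piece we use the labelling by the flow. By \eqref{rate}, every edge then satisfies $\frac12c\eta\le\arg r_i\le2C\eta$. So Lemma \ref{lem1} shows that $f_1$ is holomorphic and of polynomial growth for large $k$ in the sector
\[
-\tfrac\pi2-\tfrac14c\eta\le\arg k\le0 .
\]
Rotating the path of integration in $\mathcal Mf_1$ continues this function through the lower half-plane and across the positive axis.

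Since $L\ge2d$, we have $f_2+f_3=\cO(e^{-Tk})$ for any $T<2R(\phi)$, provided that $\alpha_1$ is close to $\frac\pi2$ and $\eta$ is small. Therefore $\mathcal Mf$ continues from below across $(0,2R(\phi))$. The conjugate path gives the continuation from above. The jump between the two is analytic on this interval and equals $2\pi ib_\phi$ near the origin. Thus $b_\phi$ continues analytically along $[0,2R(\phi))$.

To study the end point, put $\tau=2R(\phi)-t$ and $A(\phi,y,\sigma)=-\mathcal A\,\partial_\phi m\,\partial_y\alpha$. Choose $\alpha_1$ so close to $\frac\pi2$ that Lemma \ref{lem3} applies to $f_2$ and $f_3$, and that the corresponding value $y_1$ satisfies $y_1^2<\delta/4$. The error term in \eqref{cluster} then has a major that is holomorphic for $\Re t<2R(\phi)+\delta/2$.

The main term of $f_2$ has the major
\[
-\int A(\phi,y,y^2-\tau)\log(\tau-y^2)\,dy,
\]
up to a function holomorphic near $\tau=0$. On the arc, $y^2$ is close to $y_1^2$ and $\Im y^2\le0$. Hence this expression continues from $\Im t<0$ to the disc $|\tau|<y_1^2/2$. The conjugate arc behaves in the same way from above. The main term of $f_3$ is the Laplace transform of a function which equals $\int_{\sqrt\tau}^{y_1}A(\phi,y,y^2-\tau)\,dy$ for $0<\tau<y_1^2/2$. Taking the jump, we arrive at the resurgence formula
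\begin{equation}\label{resurgence}
b_\phi(t)=-\int_0^{\sqrt\tau}A(\phi,y,y^2-\tau)\,dy+E_\phi(\tau),\qquad\tau=2R(\phi)-t.
\end{equation}
Here $E_\phi$ is holomorphic and bounded in a disc that does not depend on $\phi$.

Formulas \eqref{Bphi} and \eqref{resurgence} give the continuation of $B$ to the cut neighbourhood. They also give
\[
b_\phi''(t)=\tfrac14A(\phi,0,0)\tau^{-3/2}+\cO(\tau^{-1/2}).
\]
By \eqref{amp} and the remark after \eqref{y}, $A(\phi,0,0)=\mathfrak a(\phi)>0$ wherever $R(\phi)=w$. As $t\to2w^-$, the integral \eqref{Bphi} concentrates on this set. Therefore
\[
B(t)\sim\frac14\int_0^{2\pi}\frac{\mathfrak a(\phi)\,d\phi}{(2R(\phi)-t)^{3/2}}
=\int_0^{+\infty}\frac{ke^{kt}}{2\sqrt{\pi k}}\int_0^{2\pi}\mathfrak a(\phi)e^{-2kR(\phi)}d\phi\,dk,
\]
and \eqref{blowup} follows from \eqref{const}. Finally, \eqref{split} and \eqref{Zstar} show that the jump of $\mathcal M(g/k)$ on $(0,4r_\Omega)$ is $2\pi ib$. This proves \eqref{wave} on that interval.

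\section{Asymptotics for the late coefficients}\label{section4}

\subsection{A formula for the remainder}
Assume the hypothesis of Theorem \ref{thm3}. We derive a representation of the remainder which plays the role of the integrals over adjacent contours in \cite{BH91,Nemes}.

If $\varepsilon_0$ is small, \eqref{ode} shows that $m(\phi,\alpha)$ is holomorphic and close to $\phi+\frac\pi2$ for $|\alpha|\le1.7$. The factor $q$ in \eqref{kr} is then $\zeta^{-1}\sin\zeta+\cO(\varepsilon_0)$, where $\zeta=\alpha\ell_i/2$. For $|\zeta|\le\frac\pi2$ we have
\begin{equation}\label{sinc}
\Re\frac{\sin\zeta}\zeta=\int_0^1\cos(u\Re\zeta)\cosh(u\Im\zeta)\,du\ge\frac{\sin\Re\zeta}{\Re\zeta}\ge\frac2\pi .
\end{equation}
Write $H_\phi=\sum_jk^{2-j}F_j(\alpha,k\alpha)$, as in \eqref{H}. By Lemma \ref{lem1}, there is an $x_0$ such that $F_j(\alpha,x)$ is holomorphic on the whole disc $|\alpha|\le\frac\pi2$ for real $x\ge x_0$. For $x<x_0$ it is holomorphic on a fixed smaller disc.

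Let $F_j^{(l)}(x)$ be its Taylor coefficients. By Lemma \ref{lem2}, $g_\phi\sim\sum c_n(\phi)k^{-n}$, where
\[
c_n(\phi)=\sum_{j=0}^2\int_0^{+\infty}x^{n-1-j}F_j^{(n-1-j)}(x)\,dx,\qquad c_n=\int_0^{2\pi}c_n(\phi)\,d\phi\qquad(n\ge3).
\]
Cauchy's formula and the substitution $k'=x/\alpha$ yield
\begin{equation}\label{coeff}
c_n(\phi)=\frac1{2\pi i}\oint_{|\alpha|=\pi/2}\int_{x_0/\alpha}^{\infty/\alpha}k'^{\,n-3}H_\phi(\alpha;k')\,dk'\,d\alpha+\cO(C^n).
\end{equation}
The error term comes from $x<x_0$.

For a function $F$ holomorphic on the disc, the integral $\frac1{2\pi i}\oint F(\alpha)(\alpha'/\alpha)^P(\alpha-\alpha')^{-1}d\alpha$ equals $F(\alpha')-\sum_{l<P}F^{(l)}\alpha'^{\,l}$ if $\alpha'$ is inside the circle, and $-\sum_{l<P}F^{(l)}\alpha'^{\,l}$ if it is outside. We apply this to $F_j(\cdot,x)$ with $\alpha'=x/k$ and $P=N-1-j$, and integrate over $x$. With $\alpha_k=\frac\pi2e^{-i\arg k}$, the result is
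\begin{multline}\label{remainder}
\frac1{k^2}\int_0^{\alpha_k}H_\phi(\alpha;k)\,d\alpha-\sum_{n=1}^{N-1}\frac{c_n(\phi)}{k^n}\\
=\frac1{2\pi ik^N}\oint_{|\alpha|=\pi/2}\int_{x_0/\alpha}^{\infty/\alpha}\frac{k'^{\,N-3}H_\phi(\alpha;k')}{1-k'/k}\,dk'\,d\alpha+\cO\Big(\frac{C^N}{|k|^N}\Big).
\end{multline}
The variable $k'$ ranges over a region of the plane, so the singularity at $k'=k$ is integrable.

\subsection{Proof of formula \eqref{late}}\label{sub42}
Write $\alpha=\frac\pi2e^{-i\psi}$, so that $\arg k'=\psi$. The number $\delta$ in Lemma \ref{lem3} depends only on bounds for $\rho$ and $1/\rho$ in a strip. It can therefore be chosen independently of the small constant $\varepsilon_0$.

The function $d$ is close to $2\sin\alpha$, and it has an exact critical point at $\frac\pi2$. Thus
\begin{equation}\label{mu}
d=R\big(1+\tfrac12\mu\psi^2+\cO(\psi^3)\big),\qquad\mu=\tfrac14\pi^2+\cO(\varepsilon_0).
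\end{equation}
Since $\frac14\pi^2>2$, there is a fixed $\psi_0>0$ such that, for $|\psi|\le\psi_0$, Lemma \ref{lem3} applies and
\begin{equation}\label{gain}
\Re(e^{i\psi}d)\ge R\big(1+\tfrac12\psi^2\big).
\end{equation}

Suppose that $\psi$ is farther than $\psi_0$ from $0$ and $\pi$. Then \eqref{sinc} exceeds $\frac2\pi$ by a fixed amount. Since $\sum\ell_i\ge4$, Lemma \ref{lem1} gives $H_\phi=\cO(e^{-(4+c)|k'|})$, with $c$ independent of $\varepsilon_0$. As $2R=4+\cO(\varepsilon_0)$, this part of \eqref{coeff} is exponentially smaller than $\Gamma(n)(2R)^{-n}$.

For $|\psi|\le\psi_0$, Lemma \ref{lem3} gives
\begin{equation}\label{lead}
H_\phi(\alpha;k')=k'^{\,2}e^{-2k'd}\big(\mathfrak b(\phi,\alpha)+\cO(1/k')\big),\qquad\mathfrak b\,d\alpha=-A(\phi,y,0)\,dy .
\end{equation}
The main term contributes $\mathfrak b\,\Gamma(n)(2d)^{-n}+\cO(C^n)$ to the inner integral in \eqref{coeff}. By \eqref{gain}, the error term contributes $\cO\big(\Gamma(n-1)(2R)^{-n}e^{-cn\psi^2}\big)$. The outer integral passes through the saddle $y=0$ in the imaginary direction, so Laplace's method applies.

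Near $\alpha=-\frac\pi2$ we use the substitution $(\alpha,u,k)\mapsto(-\alpha,-u,-k)$. It preserves $m$, the vertices, $k^2$ and all the $kr_i$, and so it turns $H$ into $H^-$. Altogether,
\[
c_n(\phi)=\frac{\Gamma(n-\frac12)}{2\sqrt\pi\,(2R(\phi))^{n-\frac12}}\Big(A(\phi,0,0)+(-1)^nA^-(\phi)+\cO(1/n)\Big),
\]
where $A^-$ is a continuous multiple of $\mathcal A^-(\phi+\frac\pi2,\frac\pi2,0)$. The integral over $\phi$ concentrates on the set where $R=w$. On this set $A(\phi,0,0)=\mathfrak a(\phi)$ and $A^-=0$, by \eqref{amp}. Comparison with the Mellin transform of \eqref{const} gives \eqref{late}.

\subsection{Proof of Theorem \ref{thm4}}
Let $X$ be the real Banach space of functions $f$ that are holomorphic for $|\Im s|<\delta$, real on the real axis, $\pi$-periodic and of mean zero, with $f$ and $f'$ continuous on the closed strip. We use the norm $\sup|f|+\sup|f'|$. If $\|f\|<\eta$, then $\kappa=1+f$ is the curvature of a centrally symmetric oval of perimeter $2\pi$. In Appendix \ref{appendixb} we show that all these ovals satisfy the assertion about periodic orbits. By the usual category argument, the functions that can be continued across a boundary point form a meagre subset of $X$.

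The coefficient $c_n$ is the integral of a universal polynomial in $\kappa,\kappa',\ldots$, of weight $n-1$ when $\kappa^{(j)}$ has weight $j+1$ (see \cite{Smith,OPS}). For $n=2j+3$, its quadratic part is $\mathsf q_j\int(\kappa^{(j)})^2ds$, and the monomials of higher degree contain fewer than $2j$ derivatives. We show in Appendix \ref{appendixa} that
\begin{equation}\label{qj}
|\mathsf q_j|\ge c(j+1)^{-2}4^{-j}.
\end{equation}

Put $t_0=2000\delta$. Let $E_M$ be the closed set of those $f$ for which $|c_n|\le Mn!\,t_0^{-n}$ for all $n$. By Baire's theorem, it suffices to show that no $E_M$ has an interior point.

Suppose that $f_0$ is such a point. On each line, $c_n$ is a polynomial of degree less than $n$. Markov's inequality therefore gives $|D^2c_n(f_0)(v,v)|\le Cn^4n!\,t_0^{-n}\|v\|^2$. For even $l>0$, the quantity
\[
P(l)=D^2c_n(f_0)(\cos ls,\cos ls)+D^2c_n(f_0)(\sin ls,\sin ls)=D^2c_n(f_0)(e^{ils},e^{-ils})
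\]
is a polynomial in $l$ of degree $2j$, with leading coefficient $4\pi\mathsf q_j$. Choose an even $l_0$ between $1/\delta$ and $3/\delta$, and take the difference of order $2j$ at the points $l_0,2l_0,\ldots,(2j+1)l_0$. This gives
\[
4\pi|\mathsf q_j|(2j)!\,l_0^{2j}\le C4^jn^6e^{6n}n!\,t_0^{-n}.
\]
Taking $n$th roots and using \eqref{qj}, we obtain $t_0\le4e^6\delta<2000\delta$, a contradiction.

\section{Stokes phenomenon and Berry's transition}\label{section5}

We now prove \eqref{smooth}. Note that $e^{-N}$ is comparable with $|e^{-2wk}|$, and that $\upsilon_0=\vartheta\sqrt N$ is bounded.

\subsection{The polygons outside a half circle}
We first show that $Z^*$ in \eqref{split} is negligible. In the unit circle, a polygon counted in $Z^*$ has three vertices, possibly coincident, which span a triangle with no obtuse angle. By the inequality $\sin\omega\ge2\omega/\pi$, the perimeter of this triangle is at least $4$, and it is close to $4$ only if two vertices are nearly antipodal. The chords of our oval differ from those of the circle by factors $1+\cO(\varepsilon_0)$.

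Fix a small $c_0>0$, and let $\varepsilon_0$ be much smaller. By Lemma \ref{lem1}, we may discard the polygons with $L\ge4+c_0$. Each remaining polygon consists of two small, nearly antipodal clusters, joined by two long edges. Let $S$ be the total length of its short edges in the parameter $\theta$.

As the normals do not lie in an open half circle, the interval spanned by one cluster meets the translate by $\pi$ of the interval spanned by the other. Hence every vertex is within $S$ of $\theta_1$ or $\theta_1+\pi$. The long edges are nearly normal to the boundary, so $L\ge2R(\theta_1)+S/2$.

The case $p=2$ has measure zero. For $p\ge3$, \eqref{terms} gives
\[
|I_p|\le C^p|k|^3\big(1+\log^+(1/|kr_p|)\big)e^{-(2R(\theta_1)+S/4)\Re k}.
\]
Each of the $p-2$ short edges contributes a factor $C/|k|$ on integration, and so does the relative position of the clusters. Consequently
\[
\frac{Z^*(k)}{k^2}=\cO\Big(\frac1{|k|}\int_0^{2\pi}e^{-2R(\phi)\Re k}d\phi\Big)=o\big(|k^{-\beta}e^{-2wk}|\big).
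\]

\subsection{The error function}
In \eqref{remainder}, the range away from $\psi=0$ and $\psi=\pi$ is negligible, as in Subsection \ref{sub42}. The range near $\psi=\pi$ contains no pole and contributes $\cO(N^{-1}e^{-N}(w/R)^N)$. Near $\psi=0$ we put
\[
k'=\frac N{2R}e^{\zeta/\sqrt N},\qquad\zeta=\xi+i\upsilon,\qquad k=\frac N{2R}e^{\zeta_0/\sqrt N}.
\]
The part $|\xi|>\sqrt N$ is exponentially smaller than $e^{-N}(w/R)^N$. On the rest, \eqref{gain} and \eqref{lead} bound the integrand with respect to $d\xi\,d\upsilon$ by
\[
CN^{-1/2}e^{-N}(w/R)^N\,e^{-c|\zeta|^2}\big(1+|\zeta-\zeta_0|^{-1}\big).
\]
In view of the later integration over $\phi$, it therefore suffices to find the limit when $N(R-w)$ is bounded. In that case $\zeta_0=i\upsilon_0+o(1)$.

Put $\mathscr E=\frac{\pi i}2\,\mathfrak b(\phi,\frac\pi2)N^{-1/2}e^{-2Rk}$. By \eqref{mu}, \eqref{lead} and the above bound, the right-hand side of \eqref{remainder} equals
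\[
\mathscr E\int_{-\infty}^{+\infty}e^{-\mu\upsilon^2/2}\bigg(\frac{e^{-\upsilon_0^2/2}}{2\pi i}\int_{-\infty}^{+\infty}\frac{e^{-\zeta^2/2}}{i\upsilon_0-\zeta}\,d\xi\bigg)d\upsilon+o(\mathscr E).
\]
The expression in parentheses is $\frac12\erf(\upsilon_0/\sqrt2)+\frac12\sgn(\upsilon-\upsilon_0)$.

To recover $g_\phi$ from \eqref{remainder}, we must add the integral of $k^{-2}H_\phi$ along the arc from $\alpha_k$ to $\frac\pi2$. For every $\phi$ this is $\cO(N^{-1/2}|e^{-2Rk}|)$. In our range it equals
\[
\mathscr E\int_0^{\upsilon_0}e^{-\mu\upsilon^2/2}d\upsilon+o(\mathscr E),
\]
which cancels the contribution of the sign function. By \eqref{y} and \eqref{mu}, $A(\phi,0,0)=\frac\pi2\mathfrak b(\phi,\frac\pi2)/\sqrt{R\mu}$. Hence
\[
g_\phi(k)-\sum_{n=1}^{N-1}\frac{c_n(\phi)}{k^n}=\frac{\pi i}{2\sqrt{\pi k}}A(\phi,0,0)e^{-2Rk}\Big(\erf\big(\vartheta\sqrt{w|k|}\big)+o(1)\Big).
\]
Integrating over $\phi$ and using \eqref{split} and \eqref{const}, which remains valid for these $k$, we obtain \eqref{smooth}.

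\section{Recovery of the domain}\label{section6}

Let $\Omega\in\mathscr S$. Since $w\kappa_0\ne2$, the minimum of $W$ is non-degenerate. Changing finitely many $a_n$ adds a polynomial to $B$. By Theorem \ref{thm2} and \eqref{generic}, the data of Theorem \ref{thm5} therefore determine $w$ and $w\kappa_0(2-w\kappa_0)$, and hence $\kappa_0$.

The two minima of $R$ contribute equally, by symmetry. Near one of them, write $2R=2w+z^2$ and $A\,d\phi=\sum A_{ijl}\,y^iz^j(\sigma^l/l!)\,dz$. We integrate \eqref{resurgence} over $z$. The terms with odd $i$ or odd $j$ produce no singularity at $2w$. The others reduce to beta integrals, and the coefficient of $(2w-t)^{D+1}\log(2w-t)$ is found to be
\[
\frac{(-1)^De_D}{2\pi(D+1)!},\qquad e_D=\sum_{i+j+l=D}(-1)^i\,\Gamma(i+\tfrac12)\Gamma(j+\tfrac12)A_{2i,2j,l}.
\]
Thus the data determine all the $e_D$. By \eqref{cluster}, the $e_D/e_0$ are the normalised coefficients of the formal saddle point expansion of $\iint H\,da\,db$ at the shortest chord. This expansion does not depend on the choice of coordinates.

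The rest of the argument follows the method of Zelditch \cite{Z2}. Write the boundary near the ends of the chord as the graphs of $\pm(\frac w2-f(x))$, where $f(x)=\frac12\kappa_0x^2+f_4x^4+\cdots$. We use the abscissae $x_1,x_2$ as parameters at the two ends. Then
\[
H\,da\,db\sim k^2e^{-2kd}\sum_{l\ge0}\frac{A_l(x_1,x_2)}{k^l}\,dx_1\,dx_2,\qquad d^2=(x_1-x_2)^2+(w-f(x_1)-f(x_2))^2 .
\]

We claim that $A_l$ involves derivatives of $f$ of order at most $l+1$. In the proof of Lemma \ref{lem3}, second derivatives occur at $\varepsilon=0$ in the terms with $j=0$ only through the factor $\nu$ of a short edge. By \eqref{count}, each such factor is accompanied by one power of $\varepsilon$. Every further derivative of $f$ costs either another power of $\varepsilon$ or one power of $k$ in \eqref{terms}. This proves the claim.

The coefficient $e_D$ involves derivatives of $A_l$ of order at most $2(D-l)$ and derivatives of $d$ of order at most $2D+2$. For $D\ge1$, it therefore depends on $f_{2D+2}$ only through the term $-f_{2D+2}(x_1^{2D+2}+x_2^{2D+2})$ of $d$. The Hessian of $d$ has diagonal entries $1/w-\kappa_0$ and off-diagonal entries $-1/w$. The diagonal entries of its inverse are equal, and they are non-zero because $w\kappa_0\ne1$. Hence the Gaussian moment of $x_1^{2D+2}+x_2^{2D+2}$ does not vanish.

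It follows that $e_D/e_0$ is a non-zero multiple of $f_{2D+2}$ plus a function of $w,\kappa_0,f_4,\ldots,f_{2D}$. The multiple depends only on $w$, $\kappa_0$ and $D$. By induction the data determine $f$, and by analyticity they determine $\Omega$. This proves Theorem \ref{thm5}.

\section{Discussion}\label{section7}

For every oval, we have shown that the Weyl series diverges factorially and that the first real orbit which it detects is the one that realises the width. The reason is visible in \eqref{split}. The series is generated by the polygons whose normals lie in a half circle. By \eqref{expand}, none of these is stationary until two of its normals become opposite.

We have not located the nearest \emph{complex} singularity of $B$ for a general oval. The computations in \cite{BH94} indicate that it can be the length of a complex orbit, and Theorem \ref{thm4} shows that it need not be. A corrected form of conjecture (a) presumably has to admit orbits diffracted at the singularities of the complexified boundary. Ellipses of large eccentricity would be a natural first case.

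We have also not proved divergence for non-convex domains, where \eqref{expand} has no fixed sign. The continuation of $B$ beyond a neighbourhood of $[0,2w]$ is another open problem. It bears on the question of whether the heat invariants of an oval determine its whole spectrum.

\appendix

\section{Computation of the coefficients $\mathsf q_j$}\label{appendixa}

Move the boundary with analytic normal velocity $v$. Hadamard's formula is $\dot\lambda_j=-\int v\psi_j^2\,ds$. Let $Z_v$ be the series \eqref{polygons} with $v$ in place of $h$. The computation leading to \eqref{Zg} gives $\partial_z\dot g=\partial_z^2Z_v$. Hence $\dot g=(2k)^{-1}\partial_kZ_v$, as both sides vanish at infinity.

We use arc length as the parameter and collect the terms of the expansion that are linear in $\kappa$ and its derivatives. To this order, $q=1$, $\nn(x)\cdot\nn(y)=1$ and
\[
\nu(s+\sigma,s)=\sum_{l\ge0}\frac{\kappa^{(l)}(s)}{(l+2)!}\sigma^l .
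\]
Every factor $\mathsf N$ contains $\nu$, so only $p=2$ contributes. Off the diagonal, the flat kernel of $2\mathsf T$ is $-kK_1(k|\sigma|)/(\pi|\sigma|)$. For $l\ge2$ no regularisation is needed, and the term with $l=2j+2$ in $Z_v$ is
\[
\frac{k^2}{\pi^2(2j+4)!}\int_{-\infty}^{+\infty}\sigma^{2j+2}K_1(k|\sigma|)^2d\sigma\int v\kappa^{(2j+2)}ds .
\]
On the other hand, $\dot\kappa=-v''-\kappa^2v$. So the part of $\dot c_{2j+3}$ that is linear in $\kappa$ equals $2(-1)^{j+1}\mathsf q_j\int v\kappa^{(2j+2)}ds$. Comparison yields
\[
\mathsf q_j=(-1)^j\frac{2j+1}{2\pi^2(2j+4)!}\int_0^{+\infty}x^{2j+2}K_1(x)^2dx .
\]
For $j=0$ this gives the classical value $c_3=\frac1{512}\int\kappa^2ds$. The bound \eqref{qj} follows from $K_1(x)\ge\sqrt{\pi/(2x)}\,e^{-x}$.

\section{Auxiliary estimates}\label{appendixb}

\subsection{Proof of Lemma \ref{lem1}}
In a closed subsector of $\Re z>0$ we have $|\Psi_i(z)|\le C_\eta e^{-(1-\eta/2)\Re z}$, with an additional factor $1+\log^+(1/|z|)$ for $K_0$. After extracting $e^{-(1-\eta)E}$, each edge retains a factor $e^{-c'x\ell_i}$.

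The set $U_p$ consists of $p(p-1)$ faces. On each face, the two fixed vertices divide the polygon into two paths. In each path we bound one edge by its supremum, and use the increments along the other edges as variables of integration. We choose the omitted edge to be free of the logarithm, unless it is the only edge of its path, in which case $\ell_i=2$. Each of the $p-2$ integrations gives at most $C/(1+x)$. The logarithms give at most $C(1+\log^2x)$ in total.

For the last assertion of the lemma, we fix one vertex on the closed curve and argue in the same way.

\subsection{Proof of Lemma \ref{lem2}}
Let $f(k)$ be the function in question, and let $f_l$ be the stated coefficients. Put $M(x)=(1+\log^2x)e^{-cx}$. Cauchy's estimate gives $|F^{(l)}(x)|\le C(2\varepsilon_1)^{-l}M(|x|)$. Hence $|f_l|\le C^{l+1}l!$, and the integral defining $f_l$ may be taken along the ray $\arg x=\arg k$.

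For $\varepsilon\le\varepsilon_1$, the Taylor remainder of $F$ after $P$ terms is at most $C(\varepsilon/\varepsilon_1)^PM(|x|)$. For $\varepsilon>\varepsilon_1$, the Taylor polynomial itself obeys the same bound. Therefore
\[
\Big|f(k)-\sum_{l<P}\frac{f_l}{k^l}\Big|\le\frac C{(\varepsilon_1|k|)^P}\int_0^{+\infty}x^PM(x)\,dx\le\frac{C^{P+1}P!}{|k|^P}.
\]
With $A(\sigma)=\sum f_l\sigma^l/l!$ and small $\delta$, the function $k\int_0^\delta e^{-k\sigma}A\,d\sigma$ satisfies the same estimate. Taking $P$ to be a small multiple of $|k|$ shows that the difference of the two functions is exponentially small. It remains to decrease $\delta$.

\subsection{Complex periodic orbits in a narrow strip}
Let $\kappa=1+f$ with $\|f\|<\eta$. Write $\gamma'=(\cos\psi,\sin\psi)$, so that $\psi'=\kappa$ and $|\Im\psi|\le2\delta$ in the strip. Consider an edge from $s$ to $s'$, with $|\Re(s'-s)|\le\pi$. If it has length $r$ and direction $(\cos\chi,\sin\chi)$, then $re^{\pm i\chi}=\int_s^{s'}e^{\pm i\psi}$.

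On this segment, $\psi$ differs by $\cO(\eta|s'-s|^2)$ from its linear interpolant, whose slope is $1+\cO(\eta)$. Hence there is an $\omega$, congruent to $\frac12(\psi(s')-\psi(s))$ modulo $\pi$, such that
\[
r=2\sin\omega\,(1+\cO(\eta)),\qquad\chi-\psi(s)\equiv\omega+\cO(\eta|r|^2),\qquad\psi(s')-\chi\equiv\omega+\cO(\eta|r|^2),
\]
where the congruences are modulo $2\pi$. Moreover, for fixed $s$, the function $2\chi$ is $C^1$-close to $s'+\text{const}$. So $\chi$ modulo $\pi$ determines the point $\gamma(s')$.

At a vertex of a periodic orbit, $\cos(\chi-\psi)$ is the same for the two edges. One possibility is that $\chi$ is unchanged. The orbit then returns to the previous vertex with the opposite value of $r$. Deleting these two edges preserves both stationarity and the total length. After all such deletions, either nothing is left and the length is zero, or $\chi-\psi$ changes sign at every vertex. In the second case,
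\[
\omega_{i+1}\equiv\omega_i+\cO(\eta|r_i|^2),\qquad r_{i+1}/r_i=1+\cO(\eta).
\]

Let $\hat\omega_i$ be the representative of $\omega_i$ modulo $\pi$ with $|\Re\hat\omega_i|\le\frac\pi2$. We claim that $|\Im\hat\omega_i|\le|\hat\omega_i|/10$. If not, then $|\hat\omega_i|<20\delta$. Follow the orbit from this edge until the sum of the $|\hat\omega|$ first exceeds $40\delta$. Along this stretch $\hat\omega$ changes by a factor $1+\cO(\eta\delta)$. Hence $\Im\psi$ changes by more than $80\delta/11>4\delta$, which is impossible.

It follows that $|\Re r_i|\ge0.9|r_i|$, and that all the $\Re r_i$ have the same sign. If some $|r_i|\ge\frac32$, then this edge and the next give $\sum|r_i|\ge2.9$. Otherwise all the $\Re\hat\omega_i$ have the same sign. Their sum is then a non-zero multiple of $\pi$, so $\sum|r_i|\ge4-\cO(\eta)$. In either case $|\sum r_i|\ge2$.

\end{document}
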